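\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\ve{\varepsilon}
\def\p{\partial}
\def\qed{\hfill $\Box$ \medskip}
\def\head#1{\medskip\noindent\textbf{#1}\ \,}

\begin{document}

\begin{center}{\Large\bf Scalar Curvature Descent in Higher Dimensions}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\tableofcontents}

\section{Introduction}

In this paper, we prove that positive scalar curvature descends from $X\times S^1$ to $X$ for large classes of closed manifolds $X$ of any dimension $n\ge5$. The argument uses area minimizing hypersurfaces with arbitrary singular sets, and its outcome is a closed smooth manifold.

The hypersurface method of Schoen and Yau [SY1] serves two purposes. Iterated down to surfaces it yields contradictions, and this is how it proves positive mass theorems. Applied just once it is an existence theorem: it produces a closed manifold with scalar curvature $S>0$, of one dimension less, in a prescribed bordism class. This second use underlies the topology of black hole horizons [GS] and the classification of $S>0$-manifolds. Its test case is Rosenberg's \emph{$S^1$-stability conjecture} [R2]: a closed connected $n$-manifold $X$, $n\geq5$, admits $S>0$ as soon as $X\times S^1$ does. In dimension $4$ this fails, cf.\ [R2], [LB].

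\head{Known Cases} In high dimensions the hypersurfaces may be singular. In his approach to the space-time positive mass theorem, Lohkamp [L] proposed to remove a neighborhood of the singular set so that a mean convex boundary remains. For the first purpose the singularities have since been brought under control, see [SY3], [BHHSZ], [BW1], [BW2], [HKLZ]. The preprint [O] even shows that closed oriented $S>0$-manifolds are rationally inessential.

These arguments do not close up a singular hypersurface within its bordism class. To our knowledge, the $S^1$-stability conjecture is known for $5\le n\le10$, where smooth hypersurfaces are available [SY1], [Ra], [CMSW]. Beyond this range it is known where the $S>0$-manifolds have been classified anyway, for instance for simply connected manifolds, and for spin manifolds whose fundamental group satisfies the Gromov--Lawson--Rosenberg conjecture.

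\head{General Case} We do not obtain the conjecture for all fundamental groups. We show that, in every dimension, the whole effect of the singularities is carried by the $2$-skeleton of $X$, and that it depends only on stable homotopy classes of maps on this skeleton (Theorem 4). This proves the conjecture under conditions on $H_1$ and $H_2$ alone, and for large classes of products (Theorem 1). It also shows that torus factors beyond the second never help (Theorem 2), and it constrains the topology of possibly singular horizons (Theorem 3).

In Ch.\ref{basic} we fix the terminology, in Ch.\ref{results} we state the theorems, and in Ch.\ref{outline} we describe the proofs.

\subsection{Circle Stability and Bordism}\label{basic}

\head{Definition 1} \emph{A closed manifold $X$ is \textbf{circle stable} if the existence of an $S>0$-metric on $X\times S^1$ implies the existence of such a metric on $X$.}

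\head{Definition 2} \emph{A closed connected oriented manifold is \textbf{admissible} if it is spin or if its universal cover is not spin. We write $\Omega_*$ for spin bordism in the first case and for oriented bordism in the second. A class in $\Omega_n(Y)$ is \textbf{positive} if it is represented by a closed, possibly disconnected or empty, $S>0$-manifold.}

\medskip
The positive classes form a subgroup. We use the following classical results, where $\alpha$ is the $KO$-valued index of the Dirac operator.
\begin{itemize}
\item[(F1)] A surgery in codimension $\ge3$ preserves $S>0$, and the metric needs to be changed only near the surgery sphere [GL2]. A compact $n$-manifold built from handles of index $\le n-3$ has an $S>0$-metric which is a product near the boundary [Ga].
\item[(F2)] An admissible $X^n$, $n\ge5$, admits $S>0$ if the class of its classifying map in $\Omega_n(B\pi_1(X))$ is positive [RS], Ch.4.
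\item[(F3)] For $m\ge1$, every class in $\Omega^{SO}_m(pt)$ is positive, and so is every class in $\Omega^{Spin}_m(pt)$ with $\alpha=0$. For $m\geq5$ see [GL2], [St]. For $m\le4$ these classes are zero or multiples of $[\mathbb{CP}^2]$.
\item[(F4)] If a closed spin $S>0$-manifold is mapped to a torus, then the preimage of a regular value has $\alpha=0$ [R1].
\end{itemize}

Let $K\subset X$ be the union of the handles of index $\le2$ in a handle decomposition. It has the homotopy type of a $2$-complex. For a connected CW-complex $Y$, let $\{K_+,Y_+\}$ be the abelian group of stable homotopy classes of maps, where $+$ denotes a disjoint base point.

\head{Definition 3} \emph{Two lists $f_1,\dots,f_m$ and $f'_1,\dots,f'_m$ of maps $X\to Y$ \textbf{agree stably on the $2$-skeleton} if $\sum f_i|_K=\sum f'_i|_K$ in $\{K_+,Y_+\}$.}

\subsection{The Descent Theorems}\label{results}

There is no upper bound on the dimension in any of the following results. Homology has integer coefficients.

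\head{Theorem 1 (Circle Stability)} \emph{An admissible manifold $X^n$, $n\ge5$, with fundamental group $\pi$, is circle stable in each of the following cases.
\begin{enumerate}
\item[(i)] $H_1(\pi)$ is torsion-free and $H_2(\pi)=0$.
\item[(ii)] $X=X_1\times X_2$ with $H_1(X_1)\otimes H_1(X_2)=0$.
\item[(iii)] $X=X_1\times X_2\times X_3$.
\end{enumerate}
In (ii) and (iii) the factors have positive dimension and, when $X$ is spin, each factor is assumed to have a spin structure with $\alpha=0$.}

\medskip
In case (i) we have $H^2(\pi;\Z/2)=0$, so every closed oriented manifold with this fundamental group is admissible. This case covers all homology spheres and all superperfect groups, whatever their higher homology. In case (iii) there is no condition on the fundamental groups.

\head{Theorem 2 (Two Circles Suffice)} \emph{Let $X$ be admissible, of dimension $\geq3$. If $X\times T^N$ admits $S>0$ for some $N$, then $X\times T^2$ admits $S>0$.}

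\medskip
For an initial data set $(M,g,k)$, let $\mu$ and $J$ be the energy and momentum densities. For a co-oriented hypersurface let $\theta^+=H+\mathrm{tr}\,k$, with the trace taken along the hypersurface. The boundary conditions in the next result force the existence of a marginally outer trapped surface, which may be singular.

\head{Theorem 3 (Topology of Horizons)} \emph{Let $X$ be as in Theorem 1. Assume that $X\times[0,1]$ carries an initial data set with $\mu>|J|$, such that $\theta^+<0$ on $X\times\{0\}$ and $\theta^+>0$ on $X\times\{1\}$, both co-oriented in the increasing direction. Then $X$ admits $S>0$.}

\medskip
These three theorems reduce to a statement valid for all fundamental groups.

\head{Theorem 4 (Descent modulo the $2$-Skeleton)} \emph{Let $X^n$, $n\ge5$, be admissible and assume that $X\times S^1$ admits $S>0$. If $f_1,\dots,f_m$ and $f'_1,\dots,f'_m:X\to Y$ agree stably on the $2$-skeleton, then
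\[\sum_i[X,f_i]-\sum_i[X,f'_i]\in\Omega_n(Y)\]
is positive.}

\subsection{Outline of Arguments and Techniques}\label{outline}

\head{Confinement} We do not improve the regularity of minimizers. Instead, we decide where their singularities lie. After surgeries, the metric on $X\times S^1$ is a product over $X\setminus K$, and we separate this part from $K$ by a long cylinder. The minimizer $\Sigma$ is then smooth over $X\setminus K$. Its singular set may still have dimension $n-7$, but it lies over a $2$-complex. The special role of the $2$-skeleton is familiar from the surgery theory of $S>0$-metrics, cf.\ [RS].

\head{Doubling} Next we remove a neighborhood of the singular set and double what remains. The idea of leaving a mean convex boundary is taken from [L], but we use no result of that paper. Our proof rests on the capillary graphs of Schoen and Yau [SY2]. With parameter $\tau$, their geometry degenerates only polynomially in $1/\tau$, while they contain necks of length $\tau^{-1/2}$. An exponential weight along the neck therefore traps a minimizer, which can be smoothed following Gromov [G1].

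The barriers are variants of $\mu$-bubble potentials [G2] and of the shields in [LUY]. Superharmonic functions blowing up along the singular set are used as in [BHHSZ] and [BW1].

\head{Reassembling} The double has a neck of arbitrarily large curvature lying over $K$. A stable homotopy on $K$ is a framed bordism and, after deleting some balls, it can be \emph{immersed} in codimension zero. Pulling the neck back along an immersion costs no curvature. This connects several copies of the two halves of the double, carrying the maps $f_i$ and $f_i'$. The holes left by the deleted balls map trivially to $Y$, and a second doubling closes them.

\section{Doubling without Regularity}

We prove a doubling result for manifolds whose boundary is arbitrary but is screened off by a barrier. It holds in all dimensions.

\subsection{Basic Deformations}

\head{A. Weighted Scalar Curvature} A \emph{weight} is a smooth function $w>0$. Following Perelman [P], we set
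\[S_w=S-2\Delta\log w-|\nabla\log w|^2,\qquad \Delta_w=\Delta+\nabla\log w\cdot\nabla,\qquad Ric_w=Ric-\nabla^2\log w.\]
For a function $\phi>0$ we have
\begin{equation}\label{weight}
S_{\phi^2}=S-4\,\Delta\phi/\phi,\qquad S_{w\phi}=S_w-2\Delta_w\log\phi-|\nabla\log\phi|^2 .
\end{equation}
Let $G$ be a hypersurface with unit normal $\nu$, second fundamental form $I\!I$ and $H_w=\mathrm{div}\,\nu+\p_\nu\log w$. The Gauss equation and the variation of $H_w$ in direction $\phi\,\nu$ read
\begin{equation}\label{gauss}
S^G_w=S_w-2Ric_w(\nu,\nu)+H_w^2-|I\!I|^2,
\end{equation}
\begin{equation}\label{jacobi}
L\phi:=\delta_{\phi\nu}H_w=-\Delta^G_w\phi-\big(|I\!I|^2+Ric_w(\nu,\nu)\big)\phi .
\end{equation}

\begin{lemma}\label{spectral}
(i) Let $\sigma$ be smooth and $\int4|\nabla f|^2+Sf^2\ge\int\sigma f^2$ for all compactly supported $f$. Then every compact domain has a weight with $S_w\ge\sigma$.

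(ii) A closed manifold of dimension $d\ge3$ with $S_w>0$ admits $S>0$.
\end{lemma}

\noindent\textbf{Proof} \, For (i), take $w=\phi^2$, where $\phi$ is a first Dirichlet eigenfunction of $-4\Delta+S-\sigma$ on each component of a slightly larger domain. In (ii), the operator $-4\Delta+S$ is positive by (\ref{weight}). Since $4(d-1)/(d-2)>4$, so is the conformal Laplacian. \qed

\head{B. Barriers}
\begin{definition}
A \textbf{barrier} on a compact set $A$ is a smooth family of functions $\Theta_s\ge0$, $s\ge0$, non-decreasing in $s$, with $\Theta_0=0$ and $\Theta_s\to\infty$ uniformly on $A$. Its support is the closure of the union of the supports of the $\Theta_s$. A continuous function $Q\geq0$ is a \textbf{cost} for the barrier if
\[2|\nabla\Theta_s|\le\tfrac12\Theta_s^2+Q\quad\mbox{for all }s.\]
\end{definition}

All our barriers come from one formula. For smooth functions $q>0$, $\rho\ge0$ and $0\le\chi\le1$ with $|\nabla\rho|\le q/8$, the family
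\begin{equation}\label{model}
\Theta_s=\chi\cdot q\cdot\frac{s}{1+s\rho}
\end{equation}
is a barrier on $\{\chi=1,\ \rho=0\}$. Where $\chi\equiv1$ we have $|\nabla\Theta_s|\le\Theta_s|\nabla\log q|+\Theta_s^2/8$. Where $\rho>0$ we have $s/(1+s\rho)\le1/\rho$. Hence
\begin{equation}\label{cost}
2|\nabla\Theta_s|-\tfrac12\Theta_s^2\le
\begin{cases}4|\nabla\log q|^2&\mbox{where }\chi\equiv1,\\[2pt]
2|\nabla(\chi q)|/\rho+\chi q^2/(4\rho^2)&\mbox{where }\rho>0.\end{cases}
\end{equation}

\head{C. Mean Convex Smoothing} The following is a weighted version of an observation of Gromov [G1].

\begin{lemma}\label{smooth}
Let $A$ be an open set in a closed weighted manifold and let $d$ be the distance to $\p A$. Assume that, near each point where $\p A$ is touched by a ball contained in $A$, the set $A$ is a smooth domain with $H_w\ge\delta>0$ for the outer normal. Then, for small $\ve>0$, there is a smooth compact domain $\Omega$ with
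\[A\cap\{d\ge3\ve\}\subset\Omega\subset A\quad\mbox{and}\quad H_w>0\mbox{ on }\p\Omega.\]
\end{lemma}

\noindent\textbf{Proof} \, For a function $\phi$ with $\nabla\phi\neq0$ set
\[\mathcal H\phi=\mathrm{tr}_{\nabla\phi^\perp}\nabla^2\phi+\nabla\log w\cdot\nabla\phi .\]
The superlevel sets of $\phi$ have $H_w>0$ exactly where $\mathcal H\phi<0$.

Let $x$ lie in the shell $A\cap\{\ve\le d\le3\ve\}$ and let $y\in\p A$ be a nearest point. Choose a germ of a hypersurface through $y$, disjoint from $A$, whose second fundamental form at $y$ is slightly smaller than that of $\p A$, with $H_w\geq\delta/2$. It has no focal point along the closed segment from $y$ to $x$. Thus the distance $d_x$ from this germ is smooth near $x$, with $d_x\ge d$ and $d_x(x)=d(x)$. By (\ref{jacobi}), $\mathcal Hd_x(x)\le-\delta/2+C\ve\le-\delta/4$, where $C$ depends only on a lower bound for $Ric_w$.

Add to $d_x$ a small multiple of $\mathrm{dist}(\cdot,x)^2$, subtract a still smaller constant, and extend. This gives a smooth function $\phi_x\geq d-\ve/4$ on $A$ and a ball $B_x$ around $x$ such that
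\[\phi_x(x)<d(x),\qquad\phi_x>d\ \mbox{ outside }B_x,\qquad\nabla\phi_x\neq0\ \mbox{ and }\ \mathcal H\phi_x\le-\delta/8\ \mbox{ on }\overline{B_x}.\]
Finitely many of the sets $\{\phi_x<d\}$ cover the shell. Denote the corresponding functions and balls by $\phi_j$ and $B_j$, and set
\[\phi=-a^{-1}\log\sum_je^{-a\phi_j},\qquad p_j=e^{-a\phi_j}\Big/\sum_ie^{-a\phi_i}.\]
At a non-critical point of $\phi$, let $\top$ denote the projection onto $\nabla\phi^\perp$. Since $\nabla\phi=\sum p_j\nabla\phi_j$,
\[\mathcal H\phi=\sum_jp_j\Big(\mathrm{tr}_{\nabla\phi^\perp}\nabla^2\phi_j+\nabla\log w\cdot\nabla\phi_j-a\,|(\nabla\phi_j)^\top|^2\Big).\]
On $B_j$, the $j$-th bracket is at most
\[-\delta/8+C|(\nabla\phi_j)^\top|-a|(\nabla\phi_j)^\top|^2\le-\delta/8+C^2/(4a).\]
On the rest of the shell it is at most $C$, and there $p_j\to0$ uniformly as $a\to\infty$.

For large $a$, we conclude that $|\phi-d|<\ve/2$ on the shell and that $\mathcal H\phi<0$ at all its non-critical points. By Sard's theorem there is a regular value near $2\ve$. Its level set bounds the desired $\Omega$. \qed

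\head{D. Rounded Doubles} We write $D\Omega=\p(\Omega\times[-1,1])$ for the double of $\Omega$, and $p:D\Omega\to\Omega$ for the folding map. The construction of Gromov and Lawson [GL1] works with weights.

\begin{lemma}\label{round}
If $H_w>0$ on $\p\Omega$, then $D\Omega$ has a metric and a weight $w'$ such that $p$ is $1$-Lipschitz and $S_{w'}\ge S_w\circ p$.
\end{lemma}

\noindent\textbf{Proof} \, In $\Omega\times\R$, join two horizontal copies of $\Omega$ along $\p\Omega$ by a smooth convex curve in the plane spanned by the normal direction and $\p_t$. Let $\kappa$ be the curvature of the curve and $\cos\theta\ge0$ the horizontal component of its normal. Restricting $w$ to the resulting hypersurface, we get from (\ref{gauss})
\[S_{w'}\ge S_w+c\,\kappa\cos\theta-C\cos^2\theta\qquad\mbox{for some }c,C>0.\]
We may choose the curve so that $\kappa/\cos\theta$ has a positive lower bound where $\cos\theta>0$. After shrinking the curve, $c\,\kappa\ge C\cos\theta$. \qed

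\subsection{Long Necks versus Singularities}

\begin{proposition}\label{double}\emph{\textbf{(Doubling)}}
Let $(V,g,w)$ be a compact weighted manifold with boundary. Let $\Theta^\pm$ be barriers on sets $A_\pm$, with disjoint supports and a common cost $Q$, where $A_-$ is a neighborhood of $\p V$. Assume that
\[S_w>\sigma+Q\]
for a continuous function $\sigma$, and let $A_0$ be a compact subset of the interior of $A_+$.

Then there is a smooth compact domain $\Omega\supset A_0$ in the interior of $V$, and on $D\Omega$ there are a metric, a weight $w'$ and a smooth function $\lambda:D\Omega\to[-1,1]$ such that:
\begin{enumerate}
\item[(i)] $p:D\Omega\to(V,g)$ is $1$-Lipschitz and $S_{w'}>\sigma\circ p$.
\item[(ii)] $\lambda$ is $1$-Lipschitz, non-negative on one half and non-positive on the other, and it equals $\pm1$ on the two copies of $A_0$.
\end{enumerate}
\end{proposition}

\noindent\textbf{Proof} \, Enlarge $V$ to a closed weighted manifold $\hat V$. Fix a small $r\in(0,1)$ such that the $r$-balls centered in $A_0$ lie in $A_+$, and those centered in $\hat V\setminus\mathrm{int}\,V$ lie in $A_-\cup(\hat V\setminus V)$. We may assume that all spheres of radius $r$ in $\hat V\times\R$ are smooth, with $H_w<c_1$ for some $c_1>0$.

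Choose $s_0$ with $\Theta^\pm_{s_0}>c_1+1$ on $A_\pm$. Extend $\Theta^+_s$ by zero, and extend $\Theta^-_{s_0}$ to a smooth function $k$ on $\hat V$ with $k>c_1+1$ outside $V$. Let $s(t)$ be smooth and non-decreasing, with $s=0$ for $t\le0$ and $s=s_0$ for $t\ge1$. For small $\tau>0$ we set
\[h(x,t)=\Theta^+_{s(t)}(x)-k(x)+\tau t,\qquad T=\tau^{-1/2}.\]
Below, the constants $c,C>0$ do not depend on $\tau$.

\head{A Graph with Polynomial Geometry} On $\hat V$ we solve
\begin{equation}\label{capillary}
w^{-1}\,\mathrm{div}(w\,v\,\nabla u)=h(x,u),\qquad\mbox{where }v=(1+|\nabla u|^2)^{-1/2}.
\end{equation}
This says that the graph $G$ of $u$ has $H_w=h$ for the downward normal $\nu$. Vertical translations preserve $H_w$. Therefore (\ref{jacobi}) gives
\begin{equation}\label{v}
Lv=v\cdot\nabla_xh\cdot\nu+(1-v^2)\cdot\p_th .
\end{equation}
The maximum principle, applied to (\ref{capillary}), shows $0\le u\le C/\tau$. At a minimum of $v$ we have $Lv\le Cv$, so that (\ref{v}) gives $\tau(1-v^2)\le Cv$. Thus
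\begin{equation}\label{poly}
c\,\tau\le v\le1.
\end{equation}
The same bounds hold when $\Theta^+-k$ is multiplied by a number in $[0,1]$. Since $\p_th\ge\tau$, the linearized equation is invertible, and the continuity method yields a smooth solution, as in [SY2].

Now slide a ball of radius $r$ downwards along $\{x\}\times\R$, for $x\in A_0$. At a first contact with $G$ we would have $h<c_1$. This is impossible while the center has height $\ge2$. In the same way, for $x\notin\mathrm{int}\,V$, a ball sliding upwards cannot touch $G$ while its center has height $\le T+1$. Hence
\begin{equation}\label{heights}
u<2\ \mbox{ on }A_0,\qquad u>T+1\ \mbox{ outside }\mathrm{int}\,V.
\end{equation}

\head{The Curvature of the Graph} We identify $G$ with $(\hat V,\bar g)$, where $\bar g=g+du^2$. From (\ref{weight})--(\ref{jacobi}) and (\ref{v}) we get
\[S^G_{wv}=S_w+h^2+|I\!I|^2+2Lv/v+|\nabla\log v|^2\ge S_w+h^2-2|\nabla_xh|+|\nabla\log v|^2 .\]
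The barriers have disjoint supports. So on $V$,
\[2|\nabla_xh|\le Q+\tfrac12(h-\tau u)^2\le Q+\tfrac34h^2+\tfrac32\tau^2u^2 .\]
For a small $\ve>0$, independent of $\tau$, we introduce the weight
\[\bar w=w\cdot v\cdot e^{\psi(u)},\qquad\psi(t)=\ve\sqrt{1+(t-3T/4)^2}.\]
On $G$ we have $|\nabla u|\le1$ and $\Delta^G_wu=hv$. Since $|\psi'|,|\psi''|\le\ve$, passing from $wv$ to $\bar w$ lowers the curvature by at most
\[2\ve+\ve^2+2\ve\big(|h|+|\nabla\log v|\big)\le2\ve+6\ve^2+\tfrac14h^2+|\nabla\log v|^2 .\]
For $\ve$ and $\tau$ small enough, we conclude that
\begin{equation}\label{curv}
S^G_{\bar w}\ge S_w-Q-2\ve-6\ve^2-\tfrac32\tau^2(T+1)^2>\sigma\qquad\mbox{on }\{u\le T+1\}.
\end{equation}

\head{Trapping a Minimizer} Let $\delta\in(0,1)$ satisfy $\delta\int_G\bar w\le1$. Define $\beta=1$ on $\{u<T/2\}$, $\beta=-1$ on $\{u>T\}$ and $\beta=\delta$ elsewhere. Among all subsets of $G$ with finite perimeter, let $A$ minimize
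\[\int_{\p A}\bar w-\int_A\beta\,\bar w .\]
By (\ref{poly}), $G$ has volume $\le C/\tau$. By the coarea formula, some level set of $u$ with value in $[3T/4,3T/4+1]$ has weighted area $\le C/\tau$. Comparison with the corresponding sublevel set shows
\begin{equation}\label{energy}
\int_{\p A}\bar w+\int_{\{u<T/2\}\setminus A}\bar w+\int_{\{u>T\}\cap A}\bar w\le C/\tau .
\end{equation}

On a $g$-ball $B$ of radius $\le c\tau$, the function $u$ oscillates by at most $1$. Thus $\bar w$ is constant on $B$ up to a factor $C/\tau$. Also, areas and volumes for $\bar g$ and $g$ agree up to a factor $C/\tau$. It follows that $A$ is a quasi-minimizer for the $g$-perimeter $P$:
\[P(A;B)\le C\tau^{-2}\big(P(A';B)+\mathrm{vol}_g(A\triangle A')\big)\qquad\mbox{whenever }A\triangle A'\Subset B .\]
Now fix $x\in\p A$, and let $m(\varrho)$ be the volume of $A\cap B_\varrho(x)$ or of $B_\varrho(x)\setminus A$. Comparing $A$ with $A\setminus B_\varrho(x)$ and $A\cup B_\varrho(x)$, we get from the isoperimetric inequality
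\[m^{1-1/d}\le C\tau^{-2}\,m'\qquad\mbox{for }\varrho\le c\tau^2,\ \ d=\dim V.\]
Integrating and applying the relative isoperimetric inequality, we see that $\p A$ has area $\ge\tau^C$ in $B_{c\tau^2}(x)$.

If $|u(x)-3T/4|\ge T/8$, this piece has weighted area at least $\tau^Ce^{\ve(T/8-1)}$. For small $\tau$ this contradicts (\ref{energy}), because $T=\tau^{-1/2}$. Therefore
\[\p A\subset\{|u-3T/4|<T/8\}.\]
Around any point with $u\le T/2-1$ or $u\ge T+1$, a ball of radius $c\tau$ is thus either contained in $A$ or disjoint from $A$. Its weighted volume is exponentially large, and (\ref{energy}) decides which case occurs:
\[\{u\le T/2-1\}\subset A\subset\{u<T+1\}.\]

\head{Smoothing and Doubling} Near $\p A$ we have $\beta=\delta$. Hence $H_{\bar w}=\delta$ on the regular part of $\p A$. At a point touched by a ball, any tangent cone lies in a half-space. It is therefore a hyperplane, and the point is regular, cf.\ [Si].

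Lemma \ref{smooth} now provides a smooth domain $\Omega$ with $\{u\le5\}\subset\Omega\subset\{u<T+1\}$ and $H_{\bar w}>0$. Claim (i) follows from Lemma \ref{round}, (\ref{heights}), (\ref{curv}) and $\bar g\ge g$. For (ii), take $\lambda=\pm\zeta(u)$ on the two halves, where $\zeta:\R\to[0,1]$ is smooth, with $|\zeta'|\le1$, $\zeta=1$ on $(-\infty,2]$ and $\zeta=0$ on $[4,\infty)$. \qed

\section{Singular Minimizers in $X\times S^1$}

In this chapter $X^n$, $n\ge5$, is admissible, $X\times S^1$ admits $S>0$, and $K\subset X$ is the union of the handles of index $\le2$.

\subsection{Confinement to the $2$-Skeleton}

\begin{proposition}\label{confine}\emph{\textbf{(Confinement)}}
There are a periodic $S>0$-metric on $X\times\R$ and a set $E$ with $X\times(-\infty,-R]\subset E\subset X\times(-\infty,R]$, for some $R$, such that $\Sigma=\p E$ is locally area minimizing and its singular set $Z$ lies in $\mathrm{int}\,K\times\R$.
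\end{proposition}

\noindent\textbf{Proof} \, The closure $K'$ of $X\setminus K$ is built from handles of index $j\le n-3$. By (F1) it has an $S>0$-metric $g'$ which is a product near the connected boundary $\p K'$.

\head{A Product Metric over $K'$} Consider the disjoint union $X\sqcup DK'$. Attach $K'\times[0,1]$ along $K'\subset X$ and along one half of $DK'$. This cobordism has one handle of index $j+1$ for each $j$-handle of $K'$. It leads to a copy of $X$, in which $K'$ is the untouched second half of $DK'$.

The product of this cobordism with $S^1$ has handles of index $\le n-1$. These correspond to surgeries of codimension $\ge3$ on the $(n+1)$-dimensional $S>0$-manifold $(X\sqcup DK')\times S^1$. By (F1), we obtain an $S>0$-metric on $X\times S^1$ which equals $g'+dt^2$ on $K'\times S^1$.

We now insert a product cylinder $\p K'\times[0,\ell]$ between $K'$ and $K$. We write $K'_\ell$ for the union of $K'$ and the cylinder, and we regard the cylinder as a collar belonging to $K$.

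\head{Smoothness over $K'$} Let $\Sigma_\ell$ be a mass minimizing integral cycle homologous to $X\times\{pt\}$. Its projection to $X$ has degree one. Hence, for $U\subset K'_\ell$, the \emph{excess}
\[e(U)=\mathbf M\big(\Sigma_\ell\llcorner(U\times S^1)\big)-\mathrm{vol}(U)\]
is non-negative. Comparison with $X\times\{pt\}$ gives $e(K'_\ell)\le C$, independently of $\ell$. So some segment of the cylinder of length $3$, at distance $\geq1$ from $K'$, has excess $O(1/\ell)$.

A limit of minimizers with excess tending to zero has horizontal, positively oriented tangent planes and degree one. It is therefore a single horizontal slice of multiplicity one. By Allard's theorem, the convergence is smooth on compact subsets, cf.\ [Si]. Over the middle third of our segment, $\Sigma_\ell$ is thus a graph whose $C^1$-distance from a slice tends to $0$ as $\ell\to\infty$.

We replace the part of $\Sigma_\ell$ on the $K'$-side of this middle third by that slice, interpolating over the middle third. The homology class is unchanged, since $K'_\ell\times S^1$ has the homotopy type of a complex of dimension $\le n-2$. By minimality, the excess on the $K'$-side tends to $0$. The preceding limit argument now shows that, for large $\ell$, the cycle $\Sigma_\ell$ is smooth over a neighborhood of $K'$.

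Fix such an $\ell$. The lift of $\Sigma_\ell$ to $X\times\R$ is the boundary of an integer valued function which changes by one under the deck translation. By the decomposition theorem for codimension one currents [Si], the level sets of this function have locally minimizing boundaries. One of them is the required $E$. \qed

\subsection{Doubling along the Singular Set}

We keep $\Sigma$ and $Z$ from Proposition \ref{confine} and assume $Z\neq\emptyset$. Then $n\geq7$ and $Z$ has Hausdorff dimension $\le n-7$, see [Si]. We set
\[U=\big(X\times\{\pm1\}\big)\cup\big(K\times[-1,1]\big)\subset X\times[-1,1].\]

\begin{proposition}\label{neck}\emph{\textbf{(Necks of Large Curvature)}}
For every $\Lambda>0$ there is a closed weighted $n$-manifold $D$ with a smooth map $(\xi,\lambda):D\to U$ such that:
\begin{enumerate}
\item[(i)] $S_w>0$ on $D$, and $S_w>\Lambda$ where $|\lambda|<1$.
\item[(ii)] The Lipschitz constant of $(\xi,\lambda)$ is bounded independently of $\Lambda$.
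\item[(iii)] $[D]=[X\times\{1\}]-[X\times\{-1\}]$ in $\Omega_n(U)$.
\end{enumerate}
\end{proposition}

\noindent\textbf{Proof} \, Let $c_0>0$ be the minimum of the ambient scalar curvature. For $f\in C_c^\infty(\Sigma\setminus Z)$, stability and the Gauss equation give
\begin{equation}\label{stab}
\int_\Sigma4|\nabla f|^2+S^\Sigma f^2\ge\int_\Sigma2|\nabla f|^2+c_0f^2 .
\end{equation}
We embed a neighborhood of $\Sigma$ isometrically into a Euclidean space, and we use Euclidean balls and distances. There, $\Sigma$ has bounded mean curvature. By the Sobolev inequality of Michael and Simon [MS], for each $a>0$ and every set $N\subset\Sigma$ whose measure is small enough depending on $a$,
\begin{equation}\label{small}
a\int_Nf^2\le\int_\Sigma\tfrac19|\nabla f|^2+\tfrac18c_0f^2 .
\end{equation}
Let $N_\eta$ be the $\eta$-neighborhood of $Z$ in $\Sigma$. Fix $\eta$ so that $N_{3\eta}$ lies over $\mathrm{int}\,K$ and (\ref{small}) holds for $a=\Lambda$ and $N=N_{3\eta}$. Choose a smooth function $\sigma$ with
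\[\tfrac14c_0\le\sigma\le\tfrac14c_0+\Lambda\cdot1_{N_{3\eta}},\qquad\sigma\ge\Lambda\ \mbox{ on }N_{2\eta}.\]

\head{A Potential on the Singular Set} Given $\ve>0$, cover $Z$ by finitely many balls $B_{r_j/2}(z_j)$, with $z_j\in Z$ and $\sum r_j^{n-13/2}\le\ve$. Set
\[\Phi(x)=1+\sum_jr_j^{\,n-13/2}\cdot|x-z_j|^{-\gamma},\qquad\gamma=n-5/2 .\]
For $r=|x-z_j|$ we have $\Delta r^2\ge2n-Cr$ on $\Sigma$. Hence $\Delta r^{-\gamma}\le\gamma\,r^{-\gamma-2}(-\frac12+Cr)\le C$, and $\Delta\Phi\le C\ve$. Using $\Phi^{1/2}$ as a supersolution, we get the Hardy inequality
\begin{equation}\label{hardy}
\int_\Sigma|\nabla f|^2\ge\int_\Sigma\big(\tfrac14|\nabla\log\Phi|^2-C\ve\big)f^2 .
\end{equation}
Moreover, $\Phi\ge2^{-n}r_j^{-4}$ on $B_{2r_j}(z_j)$, and the set $\{\Phi\ge3/2\}$ shrinks to $Z$ as $\ve\to0$. In particular, we may assume that this set lies in $N_{\eta/2}$, and that $\Phi>5$ on the balls $B_{2r_j}(z_j)$.

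Let $V\subset\Sigma\setminus Z$ be a smooth compact domain whose complement lies in $\bigcup_jB_{r_j/2}(z_j)$.

\head{The Barriers} We apply (\ref{model}) twice.

For $\Theta^+$, choose $\rho$ equal to $0$ outside $N_\eta$ and equal to $1$ on $N_{\eta/2}$, and let $q$ be the constant $8\sup|\nabla\rho|$. Both are independent of $\ve$. Let $\chi$ be a fixed function of $\Phi$, equal to $1$ for $\Phi\le2$ and to $0$ for $\Phi\ge3$. This is a barrier on $A_+=\Sigma\setminus N_\eta$.

For $\Theta^-$, take $q=\Phi^{1/3}$, and let $\chi$ be a fixed function of $\Phi$, equal to $0$ for $\Phi\le4$ and to $1$ for $\Phi\ge5$. By smoothing a minimum of radial cut-off functions, we find $\rho$ with $\rho=0$ on $\bigcup B_{r_j}(z_j)$ and $\rho=1$ outside $\bigcup B_{2r_j}(z_j)$, such that
\[|\nabla\rho|(x)\le C\max\{r_j^{-1}\,|\,x\in B_{2r_j}(z_j)\}.\]
On $B_{2r_j}(z_j)$ we have $q\ge c\,r_j^{-4/3}$. So $|\nabla\rho|\le q/8$ for small $\ve$. This is a barrier on a neighborhood $A_-$ of $\p V$.

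The two supports are disjoint. In both cases $\rho=1$ on the set where the cut-off $\chi$ varies, and $\Phi\le5$ there. By (\ref{cost}), there is a smooth common cost $Q$ with
\[Q\le\tfrac49|\nabla\log\Phi|^2+C_\eta\cdot1_{\{\Phi\ge3/2\}},\]
where $C_\eta$ does not depend on $\ve$.

Now we choose $\ve$ so small that (\ref{small}) also holds for $a=C_\eta$ and $N=\{\Phi\ge3/2\}$. We add $\frac{16}9$ times (\ref{hardy}) to our two instances of (\ref{small}). Together with (\ref{stab}), and for $\ve$ small, this gives
\[\int_\Sigma4|\nabla f|^2+S^\Sigma f^2\ge\int_\Sigma\big(\sigma+Q+\tfrac14c_0\big)f^2 .\]
By Lemma \ref{spectral}, the domain $V$ has a weight with $S_w>\sigma+Q$.

\head{The Double} We apply Proposition \ref{double} with $A_0=\Sigma\setminus N_{2\eta}$. Let $D=D\Omega$, and let $\xi$ be the folding map followed by the projection to $X$. The set $\{|\lambda|<1\}$ lies over $N_{2\eta}$. So $(\xi,\lambda)$ maps into $U$, and (i) and (ii) hold.

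For (iii), modify $E$ in a small neighborhood of $Z$, away from $\Omega$, to a smooth domain. Its boundary $X^*$ contains $\Omega$ and is bordant to $X$ inside $X\times\R$. The closure $\Omega'$ of $X^*\setminus\Omega$ lies over $K$. A homotopy taking place over $K$ turns $\lambda$ into the height function of $\p(\Omega\times[-1,1])$. Attaching $\Omega'\times[-1,1]$, which maps to $U$, we get a bordism from $D$ to $\p(X^*\times[-1,1])$. \qed

\section{Reassembling Closed Manifolds}

\subsection{Immersed Necks}

\noindent\textbf{Proof of Theorem 4} \, We take $\Sigma$ from Proposition \ref{confine}. If it is smooth, then it admits $S>0$ by (\ref{stab}) and Lemma \ref{spectral}. Since it is bordant to $X$ over $X$, each class $[X,f]$ is then positive. So we assume $Z\ne\emptyset$.

\head{The Stable Homotopy as a Manifold} Let $B$ be the double of $K$. It contains $K$, and the folding map is a retraction $r:B\to K$. By hypothesis, $\sum f_i\circ r=\sum f'_i\circ r$ in $\{B_+,Y_+\}$. The Pontryagin--Thom construction represents a stable homotopy between these sums by the following data:
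\begin{itemize}
\item a compact $(n+1)$-manifold $W$, with maps $\varphi:W\to B\times[-1,1]$ and $F:W\to Y$,
\item a stable isomorphism $TW\cong\varphi^*T(B\times[-1,1])$.
\end{itemize}
Near $B\times\{1\}$ and near $B\times\{-1\}$, the map $\varphi$ is a trivial $m$-fold covering and the isomorphism is $d\varphi$. On the sheets, $F$ equals $f_i\circ r$ and $f_i'\circ r$, respectively.

Together with the $f_i$ and $f_i'$, these data define a stable map $U_+\to Y_+$. The induced homomorphism $\Omega_n(U)\to\Omega_n(Y)$ is given by transversal pullback. By Proposition \ref{neck}(iii), it sends $[D]$ to the class
\[\omega=\sum[X,f_i]-\sum[X,f_i'] .\]

\head{The Immersion} In the interior of each component of $W$, choose a coordinate ball of radius $6$. Let $b$ be the radial coordinate on these balls and $b=6$ elsewhere. After a homotopy, $F$ equals a fixed point $y_0\in Y$ on the balls.

The manifold $W'=\{b\ge1/2\}$ is built from $\p W$ by handles of index $\le n$. Since $O/O(n+1)$ is $n$-connected, the stable isomorphism over $W'$ is homotopic, relative to the collar of $\p W$, to a genuine one. We now use the relative $h$-principle for equidimensional immersions of open manifolds, cf.\ [EM], with target $B\times(-1,1)$. It says that such a bundle isomorphism is homotopic, relative to the collar, to the differential of an immersion.

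We extend this homotopy over $W$. This does not change the stable map. Thus we may assume that \emph{$\varphi$ is a local diffeomorphism on $W'$}. All these choices are made before $\Lambda$ is chosen.

\head{The Pullback} Take $D$ from Proposition \ref{neck}. After a perturbation of $\varphi$ on $\{b<1/2\}$, it is transversal to $(\xi,\lambda)$. The pullback is a closed manifold $P$ with a map $F:P\to Y$, and $[P,F]=\omega$. Over $\{|\lambda|<1\}$ it is the fiber product of $D$ and $W$. Near $\{\lambda=\pm1\}$ it consists of $m$ copies of $D$.

The function $b$ lifts to $P$. On $\{b>1/2\}$, the projection $P\to D$ is a local diffeomorphism, and we pull back the metric and the weight. Then
\[S_w>0\ \mbox{ on }\{b>1/2\},\qquad S_w>\Lambda\ \mbox{ and }\ |\nabla b|\le C_1\ \mbox{ on }\{1/2<b<6\}.\]
By Proposition \ref{neck}(ii), the constant $C_1$ does not depend on $\Lambda$.

\head{Closing the Holes} Let $V=\{b\ge b_0\}$ for a regular value $b_0\in(1/2,1)$. In (\ref{model}) we take for $q$ a large multiple of $C_1$, and for $\rho$ and $\chi$ fixed functions of $b$. This gives barriers on $\{b\le1\}$ and on $\{b\ge5\}$ with disjoint supports. By (\ref{cost}), they have a common cost which is supported in $\{1\le b\le5\}$ and bounded in terms of $C_1$. We choose $\Lambda$ larger than this bound.

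Proposition \ref{double}, with $\sigma=0$, yields a domain $\Omega\supset\{b\ge11/2\}$ such that $D\Omega$ has $S_w>0$. By Lemma \ref{spectral}, $D\Omega$ admits $S>0$. Since $F=y_0$ on the closure of $P\setminus\Omega$, we can map $D\Omega$ to $Y$ by $F$ on one half and by $y_0$ on the other. The resulting class is
\[[P,F]-[P,y_0].\]
The last term is the image of $\omega$ under $Y\to\{y_0\}\subset Y$, which is $m[X,y_0]-m[X,y_0]=0$. Hence $\omega$ is positive. \qed

\subsection{Products, Tori and Horizons}

Throughout, $f:X\to B\pi$ denotes the classifying map. We use one elementary fact: by the Hurewicz theorem, every stable map from $K_+$ to a complex with no reduced homology in degrees $\le2$ is null.

\head{Proof of Theorem 1} Assume that $X\times S^1$ admits $S>0$. By (F2), it suffices to show that $[X,f]$ is positive.

(i) Choose based maps $s_1,\dots,s_k:S^1\to B\pi$ and $r_1,\dots,r_k:B\pi\to S^1$ representing dual bases of $H_1(\pi)$ and $H^1(\pi)$. The stable self-map $1-\sum s_ir_i$ of $B\pi$ vanishes on $\bigvee S^1$. So it factors through the cofiber of $\bigvee s_i$. By our hypothesis, this cofiber has no reduced homology in degrees $\le2$.

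Let $c$ be the constant map. It follows that the two lists of length $k+1$
\[f,c,\dots,c\qquad\mbox{and}\qquad s_1r_1f,\dots,s_kr_kf,c\]
agree stably on the $2$-skeleton. By Theorem 4, it remains to see that $[X,c]$ and the classes $[X,r_if]\in\Omega_n(S^1)$ are positive.

Let $X'$ be a regular fiber of $r_if$. Then $[X,r_if]=[X,c]\pm[X'\times S^1,\mathrm{pr}]$, where in the spin case the circle has the bounding structure. In that case (F4), applied to the maps from $X\times S^1$ to $S^1$ and to $T^2$, gives $\alpha(X)=\alpha(X')=0$. Now (F3) shows that both summands are positive.

(ii), (iii) Write $B\pi=Y_1\times\dots\times Y_l$, where $Y_i=B\pi_1(X_i)$ and $l=2$ or $3$. For $I\subset\{1,\dots,l\}$, let $e_I$ be the self-map which replaces the coordinates in $I$ by base points. The stable self-map
\[\sum_I(-1)^{|I|}e_I=\prod_i(1-e_{\{i\}})\]
of $B\pi_+$ factors through $Y_1\wedge\dots\wedge Y_l$. This complex has no reduced homology in degrees $\le2$. For $l=3$ this is automatic, and for $l=2$ it is our hypothesis, by the K\"unneth formula.

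By Theorem 4, the class $\sum_I(-1)^{|I|}[X,e_If]$ is positive. For $i\in I$, the map $e_If$ is constant along the factor $X_i$. By (F3), we can replace this factor by an $S>0$-manifold without changing the class. Hence all terms with $I\ne\emptyset$ are positive, and so is $[X,f]$. \qed

\head{Proof of Theorem 2} For $N\le2$ there is nothing to prove. For $N\ge3$ write
\[X\times T^{N-1}=(X\times T^{N-3})\times S^1\times S^1,\]
and give all circles the bounding spin structure. If $X$ is spin, then $\alpha(X)=0$ by (F4), so all three factors have $\alpha=0$. By Theorem 1(iii), the manifold $X\times T^{N-1}$ admits $S>0$. The claim follows by downward induction on $N$. \qed

\head{Proof of Theorem 3} By Theorem 1, it suffices to find an $S>0$-metric on $X\times S^1$.

We use the regularized Jang equation, which prescribes the value $\tau u$ for the null expansion of the graph of $u$. Under our boundary conditions there is a $\delta>0$ such that, for all small $\tau>0$, this equation has a smooth solution in the interior with $\tau u\geq\delta$ near one boundary component and $\tau u\le-\delta$ near the other, see [E], [AEM]. On the graph, the identity of Schoen and Yau [SY2], in the form given in [BW2], provides a vector field $\Xi$ with
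\[\tfrac12S-|\Xi|^2+\mathrm{div}\,\Xi\ge\mu-|J|-C|\tau u| .\]
Let $c=\min(\mu-|J|)>0$. Fix a large $T$, and then take $\tau$ small. For test functions $\phi$ supported in $\{|u|<T+1\}$, integration by parts gives $\int2|\nabla\phi|^2+S\phi^2\ge c\int\phi^2$.

We may assume that $\pm T$ are regular values. By Lemma \ref{spectral}, the compact domain $V=\{|u|\le T\}$ has a weight with $S_w\ge c$. On the graph we have $|\nabla u|\le1$. So (\ref{model}), with $q=1$ and with $\rho$ and $\chi$ functions of $u$, gives disjointly supported barriers on $\{|u|\le2\}$ and on $\{|u|\ge T-1\}$ whose cost is $O(T^{-2})$.

For large $T$, Proposition \ref{double} yields a domain $\Omega\supset\{|u|\le1\}$ whose double admits $S>0$. Let $X_0=\{u=t_0\}$ be a regular level set with $|t_0|<1$. It is bordant to $X$ over $X$. Remove a tube around $X_0\times\{0\}$ from $\Omega\times[-1,1]$. What remains is a bordism from $D\Omega$ to $X_0\times S^1$. It maps to $X\times S^1$, by the projection to $X$ and by the argument of the vector $(u-t_0,t)$. Thus the class of $X\times S^1$ in $\Omega_{n+1}(B\pi\times S^1)$ is positive, and (F2) completes the proof. \qed

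\end{document}
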